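\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\dbar}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon_{\lambda}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\zcal}{\mathcal{Z}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{conj}[theo]{{\sc Conjecture}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Complex zeros on Anosov surfaces]{A rate of equidistribution for the complex zeros of all eigenfunctions on an Anosov surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
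Zelditch proved that the normalized complex zero currents of a quantum ergodic sequence of eigenfunctions converge in a Grauert tube to $\frac{i}{\pi}\ddbar|\xi|_g$. On a real analytic surface with Anosov geodesic flow, we prove this formula for every eigenfunction of frequency $\lambda$ with remainder $O\big((\log\log\lambda/\log\lambda)^2\big)$, and we prove equidistribution down to the scale $(\log\log\lambda/\log\lambda)^{1/2}$. We deduce that all orders of vanishing and doubling exponents are $O(\lambda\log\log\lambda/\log\lambda)$. A larger power of $\log\lambda$ in either bound would improve B\'erard's estimate for eigenvalue multiplicities. In higher dimensions we obtain a rate on average over the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

On a compact real analytic Riemannian manifold, an eigenfunction of frequency $\lambda$ behaves in many respects like a polynomial of degree $C\lambda$. For instance, Donnelly and Fefferman \cite{DF} showed that its nodal volume and its orders of vanishing are $O(\lambda)$. When the geodesic flow is ergodic, Zelditch \cite{Z} found the limit distribution of the complex zeros along a subsequence of density one. This article concerns the remainder in his limit formula. On Anosov surfaces we estimate it for each individual eigenfunction, with no quantum ergodicity hypothesis and no exceptional subsequence.

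We first fix notation. Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension $m$, and let
$$\Delta_g\phi=\lambda^2\phi,\qquad \|\phi\|_{L^2(M)}=1 .$$
We allow $\phi$ to be complex valued. The Grauert tube $M_\tau$ is the ball bundle $\{|\xi|_g<\tau\}$ with the adapted complex structure of \cite{GS,LS}. We fix any $\tau_0>0$ such that this structure and all eigenfunctions extend to a neighborhood of $\overline{M_{\tau_0}}$, with holomorphic extensions satisfying
\begin{equation}\label{BDM}
\sup_{M_{\tau_0}}|\phi^{\C}|\le C(1+\lambda)^Ce^{\tau_0\lambda}.
\end{equation}
By a theorem of Boutet de Monvel \cite{Bou,St}, every sufficiently small $\tau_0$ has this property. The current of integration over the complex zeros is $[Z_{\phi^{\C}}]=\frac{i}{\pi}\ddbar\log|\phi^{\C}|$. The main theorem of \cite{Z} states that
\begin{equation}\label{ZEL}
\frac{1}{\lambda}[Z_{\phi^{\C}}]\to\frac{i}{\pi}\ddbar|\xi|_g
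\end{equation}
weakly along every quantum ergodic sequence. Our signs are chosen so that both sides are positive currents.

Let $\mu$ be the Liouville probability measure on $S^*M$. For $v\in S^*M$ let $c_v$ be the corresponding geodesic, continued to complex time, and put $\zeta(v,\tau)=c_v(-i\tau)$. At this point $|\xi|_g=\tau$. We measure the error in (\ref{ZEL}) by
$$\ecal(\phi)=\sup_{0\le\tau\le\tau_0}\int_{S^*M}\Big|\frac1\lambda\log|\phi^{\C}(\zeta(v,\tau))|-\tau\Big|\,d\mu(v),$$
and we write
$$\eps=\frac{\log\log\lambda}{\log\lambda}.$$
Throughout, $\lambda$ is sufficiently large, and the constants $c,C>0$ do not depend on $\phi$ or $\lambda$. The main result is:

\begin{theo}\label{RATE}
Let $(M,g)$ be a real analytic surface with Anosov geodesic flow. Then every eigenfunction satisfies $\ecal(\phi)\le C\eps^2$. In particular, for every $C^2$ form $\psi$ of type $(1,1)$ with compact support in $M_{\tau_0}$,
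$$\Big|\frac1\lambda\int_{Z_{\phi^{\C}}}\psi-\frac{i}{\pi}\int\ddbar|\xi|_g\wedge\psi\Big|\le C\Big(\frac{\log\log\lambda}{\log\lambda}\Big)^2\|\psi\|_{C^2}.$$
\end{theo}

This applies to all real analytic surfaces of negative curvature. The support of $\psi$ may meet the real surface $M$, along which the limit current is singular. Away from $M$ there is also a local estimate.

\begin{theo}\label{SMALL}
Under the same hypotheses, let $K\subset M_{\tau_0}\setminus M$ be compact. If $\psi$ is supported in a ball of radius $\rho\ge\eps^{1/2}$ contained in $K$, then
$$\Big|\frac1\lambda\int_{Z_{\phi^{\C}}}\psi-\frac{i}{\pi}\int\ddbar|\xi|_g\wedge\psi\Big|\le C_K\,\eps\,\rho^4\|\psi\|_{C^2}.$$
\end{theo}

For a bump form adapted to the ball, the main term is of order $\rho^4$ and $\|\psi\|_{C^2}$ is of order $\rho^{-2}$. Thus the zeros of every eigenfunction are equidistributed at all scales $\rho\gg\eps^{1/2}$. The proof also improves the Donnelly--Fefferman estimates in the real domain.

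\begin{cor}\label{REAL}
Under the same hypotheses, for every eigenfunction, every $x\in M$ and every $\rho>0$,
$$\sup_{B(x,2\rho)}|\phi|\le e^{C\lambda\eps}\sup_{B(x,\rho)}|\phi| .$$
Hence $\phi$ vanishes to order at most $C\lambda\log\log\lambda/\log\lambda$ at each point. If $\phi$ is real and $\rho\ge\eps$, its nodal set has length at most $C\lambda\rho^2$ in $B(x,\rho)$.
\end{cor}

The powers of $\log\lambda$ in Theorem \ref{RATE} and in the bound on orders of vanishing meet a classical barrier. We show in \S\ref{FINAL} that a larger power in either one would improve, by a power of $\log\lambda$, the bound $O(\lambda/\log\lambda)$ for eigenvalue multiplicities which follows from B\'erard's theorem \cite{Be}. We know of no such improvement for general Anosov surfaces.

In higher dimensions, the easier half of the argument gives a rate in the mean.

\begin{theo}\label{MEAN}
Let $(M,g)$ be real analytic of dimension $m\ge3$, with Anosov geodesic flow. For any orthonormal basis $\{\phi_j\}$ of eigenfunctions,
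$$\lambda^{-m}\sum_{\lambda/2\le\lambda_j\le\lambda}\ecal(\phi_j)\le C\eps^{1/(m-1)} .$$
\end{theo}

\subsection{Discussion and outline of the proof}

The central object is the set $\wcal\subset T^*M$ where the coefficient of $\phi$ against a Gaussian coherent state is at least $e^{-2\sqrt\lambda}$; it is defined in \S\ref{CS}. Since (\ref{ZEL}) involves only $\lambda^{-1}\log|\phi^{\C}|$, so weak a lower bound is enough. The main step is to show that $\wcal$ has few holes.

\begin{lem}\label{HOLES}
On a real analytic Anosov surface there is $r_0>0$ such that, for $0<r\le r_0$,
$$\mu\{v\in S^*M: d(v,\wcal)>4r\}\le C\,\frac{\log^2(1/r)}{\log\lambda}.$$
\end{lem}

To prove it we reduce $\phi$, near one point of phase space, to a function $F$ of one variable. The position and frequency variables of $F$ parametrize the stable and unstable curves through that point. The holes met in the past confine $F$ to a set of small measure, and the holes met in the future produce regularly occurring gaps in its spectrum. An uncertainty principle (Proposition \ref{UP}) shows that the measure cannot be smaller than the square of the size of the gaps.

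Next put
\begin{equation}\label{PARAM}
s=\frac1{\log\lambda},\qquad t_*=c_*\log\log\lambda,
\end{equation}
where $c_*>0$ is a small constant, and define
$$\gcal=\{G^tv:\ v\in S^*M,\ d(v,\wcal)\le4s^5,\ |t|\le t_*\},$$
where $G^t$ is the geodesic flow. Hyperbolicity converts Lemma \ref{HOLES} into the following statement.

\begin{lem}\label{DENSE}
On a real analytic Anosov surface,
$$\sup_{v\in S^*M}d(v,\gcal)\le C\eps^{1/2},\qquad \int_{S^*M}d(v,\gcal)^2\,d\mu\le C\eps^2,$$
and $d(S^*_xM,\gcal)\le C\eps$ for all $x\in M$.
\end{lem}

The last step is potential theory, and holds in any dimension.

\begin{lem}\label{POT}
If $\gcal\ne\emptyset$, then $\ecal(\phi)\le C\big(s^2+\int_{S^*M}d(v,\gcal)^2\,d\mu\big)$.
\end{lem}

We now compare with earlier work. The passage from lower bounds on mass to the distribution of zeros by plurisubharmonicity is due to Nonnenmacher--Voros \cite{NV}, Shiffman--Zelditch \cite{SZ} and Zelditch \cite{Z}. That argument needs only that the semiclassical measures have full support. Dyatlov--Jin \cite{DJ2} and Dyatlov--Jin--Nonnenmacher \cite{DJN} proved full support on hyperbolic and on Anosov surfaces, using the fractal uncertainty principle of \cite{BD}. So the qualitative formula (\ref{ZEL}) for the full sequence on such surfaces follows from their work. What we add is the rate and the scale, and our proof does not use their results.

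Chang--Zelditch \cite{CZ} proved (\ref{ZEL}) away from $M$ at scales $(\log\lambda)^{-\alpha}$, for a dimensional constant $\alpha>0$, on negatively curved manifolds. Hezari \cite{He} obtained logarithmic improvements for orders of vanishing. Both results rest on small-scale quantum ergodicity and concern subsequences of density one.

Our uncertainty principle is proved with an auxiliary polynomial. It is a continuous relative of the argument of Dyatlov--Jin \cite{DJ1} for discrete Cantor sets. A qualitative uncertainty principle involving periodic gaps and sets of density zero appears in \cite{AO}. The propagation of wave packets by truncated Hermite expansions in \S\ref{PROPAG} follows an idea of Hagedorn--Joye \cite{HJ}.

\subsection{A conjecture}

Our results fall short of the following statements, neither of which we prove.

\begin{conj}
Theorems \ref{RATE} and \ref{SMALL} and Corollary \ref{REAL} hold with $1/\log\lambda$ in place of $\eps$. On a real analytic Anosov manifold of any dimension, $\ecal(\phi)=O((\log\lambda)^{-c})$ for all eigenfunctions.
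\end{conj}

In \S\ref{FINAL} we point out where the factor $\log\log\lambda$ and the restriction to surfaces enter. For results on supports of semiclassical measures in higher dimensions see \cite{ADM,KM}.

\section{Grauert tubes, Anosov flows and coherent states}

From now on the geodesic flow is Anosov, and
$$h=\lambda^{-1},\qquad \sigma=h^{1/4},\qquad \hbar=h/\sigma^2=h^{1/2}.$$

\subsection{The potential}

Each map $t+i\tau\mapsto c_v(t+i\tau)$ is holomorphic on $|\tau|<\tau_0$, and $\zeta(G^tv,\tau)=c_v(t-i\tau)$. We have $\sup_M|\phi|\le\lambda^C$. Together with (\ref{BDM}) and the three lines theorem, this gives $|\phi^{\C}|\le\lambda^{C_0}e^{\lambda|\xi|_g}$ for some $C_0$. Hence
$$I:=|\xi|_g-h\log|\phi^{\C}|+C_0h\log\lambda\ \ge0,$$
and
\begin{equation}\label{PL}
\frac1\lambda[Z_{\phi^{\C}}]-\frac i\pi\ddbar|\xi|_g=-\frac i\pi\ddbar I .
\end{equation}
For each $v$, the function $(t,\tau)\mapsto I(\zeta(G^tv,\tau))$ is superharmonic, or identically $+\infty$, on the strip $0<\tau<\tau_0$.

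\subsection{The geodesic flow}

We extend $G^t$ to $T^*M$ as the Hamilton flow of $\frac12|\xi|_g^2$. On $\{|\xi|_g\le2\}$ its first and second derivatives are $O(e^{C|t|})$.

When $m=2$ and $v\in S^*M$, let $J_t(v)$ be the factor by which $dG^t$ expands the unstable line if $t\ge0$, and the stable line if $t\le0$. It is multiplicative along orbits for times of equal sign. For some $\Lambda>0$,
\begin{equation}\label{J}
ce^{c|t|}\le J_t(v)\le e^{\Lambda|t|},\qquad \|dG^t(v)\|\le CJ_t(v).
\end{equation}
When $m\ge3$ we simply put $J_t=e^{\Lambda|t|}$, with $\Lambda$ so large that (\ref{J}) holds.

We use the following standard facts about Anosov surfaces.
\begin{itemize}
\item The stable and unstable curves are uniformly smooth.
\item If the image of an unstable arc under $G^t$, $t\ge0$, has length at most $1$, then $J_t$ is constant on the arc up to a bounded factor. The same holds for stable arcs with time reversed.
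\item The strong and weak foliations are absolutely continuous, with densities and holonomy Jacobians locally bounded above and below.
\item The unstable line is transverse to the plane spanned by the flow direction and the fiber of $S^*M$ \cite{Kl}.
\end{itemize}
In every dimension the flow is exponentially mixing \cite{Do,Li}:
\begin{equation}\label{MIX}
\Big|\int f_1\,(f_2\circ G^t)\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|\le Ce^{-c|t|}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.
\end{equation}

\subsection{Coherent states}\label{CS}

An orthonormal frame $\omega$ determines normal coordinates $y$, and coordinates $z=(y,\eta)$ on $T^*M$. Let $\phi_\omega=(\det g)^{1/4}\phi$ in these coordinates. Then
$$P_\omega\phi_\omega=0,\qquad P_\omega=\tfrac12\Big(\sum_{j,k} hD_j\,g^{jk}\,hD_k+h^2V_\omega-1\Big).$$
The coefficients are real, and extend as bounded holomorphic functions to a complex ball independent of $\omega$. Fix $\epsilon_0>0$ much smaller than the radius of this ball. Fix also a smooth cutoff $0\le\chi\le1$, supported in $|y|<3\epsilon_0$ and equal to $1$ on $|y|\le2\epsilon_0$.

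Put
$$\gamma_{(y_0,\eta)}(y)=(\pi h)^{-m/4}e^{i\eta\cdot y/h-|y-y_0|^2/2h},\qquad \gamma=\gamma_0 .$$
For $q\in T^*M$, let $\acal(q)$ be the maximum of $|\langle\chi\phi_\omega,\gamma_z\rangle|$ over the frames $\omega$ in which $q$ has coordinates $z=(y,\eta)$ with $|y|\le\epsilon_0$. We define
$$\wcal=\{q:\ \acal(q)\ge e^{-2/\hbar}\}.$$
We recall from \cite{Ma} that $(2\pi h)^{-m}\int\langle\cdot,\gamma_z\rangle\gamma_z\,dz$ is the identity. By ellipticity, for $|y|\le\epsilon_0$,
\begin{equation}\label{ELL}
\langle\chi\phi_\omega,\gamma_z\rangle=O\big(h^\infty(1+|\eta|)^{-\infty}\big)\quad\mbox{if }\ \big||\eta|_g-1\big|\ge h^{1/3}.
\end{equation}
If $S$ is an affine symplectic map of $\R^{2m}$, we write $\hat S$ for its unitary (metaplectic) quantization, which is defined up to a phase.

\section{An uncertainty principle}

In this section $\hbar$ is an arbitrary small parameter. We write $\hat F(\xi)=(2\pi\hbar)^{-1/2}\int e^{-ix\xi/\hbar}F(x)\,dx$, and call the support of $\hat F$ the spectrum of $F$. Put $\gamma^\hbar(x)=(\pi\hbar)^{-1/4}e^{-x^2/2\hbar}$.

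\begin{prop}\label{UP}
There is an absolute constant $a_0>0$ with the following property. Let $0<a\le a_0$ and $\hbar\le a^2$. Suppose that:
\begin{enumerate}
\item $Y\subset\R$ is a union of at most $1/\hbar$ intervals $Y_j$, each of length at most $2$, at mutual distance at least $a$;
\item $X\subset[-1,1]$ is a union of non-overlapping intervals of equal length $\ell\ge\hbar^{1/2}$, and $|X|\le a^2$;
\item $\|F\|_{L^2(\R)}\le1$ and $\|F\|_{L^2([-1,1]\setminus X)}+\|\hat F\|_{L^2(\R\setminus Y)}\le e^{-1/2\hbar}$.
\end{enumerate}
Then $|\langle F,\gamma^\hbar\rangle|\le e^{-a/100\hbar}$.
\end{prop}

\begin{proof}
Let $x_i$ be the midpoints of the intervals of $X$. Put $k=\lceil15\ell/\hbar\rceil$, $n=\lfloor a/16\hbar\rfloor$, and
$$\Theta(x)=p(x)\Big(\frac{\sin8x}{8x}\Big)^n,\qquad p(x)=\prod_i(x-x_i)^k .$$
The degree $D$ of $p$ satisfies $D\le16a^2/\hbar\le n$. Hence
\begin{equation}\label{THETA}
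|\Theta|\le2^D\ \mbox{ on }[-1,1],\qquad |\Theta|\le4^{-n}\ \mbox{ on }\R\setminus[-1,1].
\end{equation}
The spectrum of $\Theta$ lies in $[-a/2,a/2]$.

Define $F_j$ by $\hat F_j=1_{Y_j}\hat F$, and put $u_j=\Theta F_j$ and $u=\sum u_j$. The spectra of the $u_j$ lie in non-overlapping intervals of length at most $3$, so the $u_j$ are orthogonal.

Each $u_j$ is entire and vanishes to order $k$ at every $x_i$. Let $\tilde u_j$ be the modulation of $u_j$ whose spectral interval is centered at $0$. Apply Taylor's formula with integral remainder on each interval of $X$, and then Plancherel's theorem. This gives
$$\|u_j\|_{L^2(X)}\le\frac{\ell^k}{k!}\|\tilde u_j^{(k)}\|_{L^2(X)}\le\frac{(2\ell/\hbar)^k}{k!}\|u_j\|\le e^{-k}\|u_j\|.$$
By Cauchy--Schwarz, $\|u\|_{L^2(X)}\le\hbar^{-1/2}e^{-k}\|u\|\le\frac12\|u\|$. Therefore, by hypothesis (3) and (\ref{THETA}),
\begin{equation}\label{USMALL}
\|u\|\le2\|u\|_{L^2(\R\setminus X)}\le2\big(2^De^{-1/2\hbar}+4^{-n}\big)\le4^{1-n}.
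\end{equation}

It remains to divide by $\Theta$. Let $F_*$ be the sum of those $F_j$ for which $Y_j$ meets $[-1,1]$. Then $|\langle F-F_*,\gamma^\hbar\rangle|\le2e^{-1/2\hbar}$ and $\|\Theta F_*\|\le\|u\|$. In the integral $\int F_*\gamma^\hbar$, move the contour to the line $\Im x=\delta:=a/1000$. Both $F_*$ and $\Theta F_*$ have spectrum in $[-4,4]$, so this increases their $L^2$ norms by a factor at most $e^{4\delta/\hbar}$.

On the part of the line where $|\Re x|\le\frac1{10}$ we have $|\Theta|\ge\delta^D2^{-n}$. This is at least $e^{-n/10}2^{-n}$ if $a_0$ is small. On the rest of the line we use the decay of the Gaussian. With (\ref{USMALL}) we obtain
$$|\langle F_*,\gamma^\hbar\rangle|\le e^{(4\delta+\delta^2/2)/\hbar}\big(4\cdot2^{-n}e^{n/10}+e^{-1/200\hbar}\big)\le e^{-a/50\hbar}$$
for small $a_0$, which proves the proposition.
\end{proof}

\section{Propagation of Gaussian states}\label{PROPAG}

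Let $\omega_t$, $0\le t\le T$, be a piecewise smooth path of frames of bounded speed. Let $\alpha(t)\in\{0,\pm1\}$ be piecewise constant, and write $\phi_t=\phi_{\omega_t}$. The motion of the chart is generated by a uniformly analytic vector field $B_t$, and $\partial_t\phi_t=(B_t\cdot\nabla+\frac12{\rm div}B_t)\phi_t$. Hence
$$(hD_t+H_t)\phi_t=0,\qquad H_t=\alpha(t)P_{\omega_t}-\tfrac12(B_t\cdot hD+hD\cdot B_t).$$
The operator $H_t$ is symmetric. The Hamilton flow $\Phi_t$ of its principal symbol is the geodesic flow for time $\int_0^t\alpha$, read in the moving chart.

\begin{lem}\label{PROP}
Let $T\le\log\lambda$. Let $S_0$ be an affine symplectic map, and let $S_t$ be the first order Taylor polynomial of $\Phi_t\circ S_0$ at $0$. Assume that $z_t=S_t(0)=(y_t,\eta_t)$ satisfies $|y_t|\le\epsilon_0$ and $|\eta_t|\le2$, and that $\|dS_t\|\le\sigma^{-1/5}$, for $0\le t\le T$. Suppose that
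$$A:=|\langle\chi\phi_0,\hat S_0\gamma\rangle|\ge e^{-2/\hbar}.$$
Then there is $z$ with $|z-z_T|\le C\sigma\|dS_T\|$ and $|\langle\chi\phi_T,\gamma_z\rangle|\ge h^mA$.
\end{lem}

\begin{proof}
Put $N=\lceil8/\hbar\rceil$, so that $Nh\asymp\sigma^2$. Let $\ncal$ be the number operator of the harmonic oscillator with ground state $\gamma$. Let $\Pi_N$ be the projection onto the span $\hcal_N$ of the Hermite functions of degree at most $N$. Each of the operators $y_j$, $hD_j$ changes the degree by $\pm1$ and has norm at most $C\sigma$ on $\hcal_{3N}$. This remains true after conjugation by $e^{\ncal}$.

Replace the coefficients of $H_t$ by their Taylor polynomials of degree $N$ at $y_t$. On the support of $\chi$ this changes them by $O(e^{-N})$ in $C^1$. The resulting operator is still symmetric. Write it as $Q_t+R_t$, where $Q_t$ is the Weyl quantization of the second order Taylor polynomial of the principal symbol at $z_t$. Then $R_t$ is a linear combination of products of $k\le N+2$ factors $y_j-y_{t,j}$ and $hD_j-\eta_{t,j}$. The sum of the absolute values of the coefficients is at most $C^k$ for $k\ge3$, and at most $Ch$ for $k\le2$.

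Choose the phase of $\hat S_t$ so that $(hD_t+Q_t)\hat S_t=0$, and put $\tilde R_t=\hat S_t^{-1}R_t\hat S_t$. The conjugation turns each factor into a linear form in $(y,hD)$ with coefficients $O(\sigma^{-1/5})$. Summing over $k$, we get
$$\|e^{\ncal}\tilde R_te^{-\ncal}\Pi_N\|\le C(\sigma^{12/5}+h).$$
Let $u_t\in\hcal_N$ solve the finite dimensional system
$$(hD_t+\Pi_N\tilde R_t)u_t=0,\qquad u_0=\gamma .$$
By symmetry $\|u_t\|=1$. By Gronwall's inequality,
$$\|e^{\ncal}u_t\|\le\exp\big(CT(\sigma^{2/5}N+1)\big)\le e^{N/4}.$$
It follows that $\|(1-\Pi_N)\tilde R_tu_t\|\le e^{-3N/4}$.

Put $\psi_t=\hat S_tu_t$. For $|\beta|\le2$ we have $\|(hD)^\beta\psi_t\|\le C$ and
$$\|(y_j-y_{t,j})^N(hD)^\beta\psi_t\|\le C(C\sigma^{4/5})^N .$$
So $\psi_t$ and $hD\psi_t$ are $O(e^{-N})$ in $L^2$ on the support of $d\chi$. Altogether, $(hD_t+H_t)(\chi\psi_t)=O(e^{-3N/4})$ in $L^2$. Hence $\langle\chi\phi_t,\psi_t\rangle$ varies by at most $e^{-N/2}\le e^{-4/\hbar}$, and $|\langle\chi\phi_T,\psi_T\rangle|\ge A/2$.

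Finally we expand $\psi_T$ in coherent states. Since $\gamma_z$ is an eigenvector of the operators $y_j+ihD_j$, and since
$$\|(y_j-ihD_j-y_{T,j}+i\eta_{T,j})^N\psi_T\|\le(C\sigma\|dS_T\|)^N,$$
we have $|\langle\psi_T,\gamma_z\rangle|\le(C\sigma\|dS_T\|/|z-z_T|)^N$. Thus, in the formula
$$\langle\chi\phi_T,\psi_T\rangle=(2\pi h)^{-m}\int\langle\chi\phi_T,\gamma_z\rangle\langle\gamma_z,\psi_T\rangle\,dz,$$
the complement of a ball $|z-z_T|\le C\sigma\|dS_T\|$ contributes $O(h^{-m}e^{-N})$. The ball has volume less than $1$, so it contains a point $z$ as required.
\end{proof}

Iteration shows that $\wcal$ follows orbits, with an error governed by the local expansion rate.

\begin{lem}\label{FOLLOW}
Let $v\in S^*M$ and $\delta\ge\sigma$. Suppose that $\acal(q)\ge e^{-3/2\hbar}$ for some $q$ with $d(q,v)\le\delta$. Then
$$d(G^tv,\wcal)\le C\delta J_t(v)\qquad\mbox{whenever }\ \delta J_t(v)\le c .$$
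\end{lem}

\begin{proof}
We take $t=n$ to be a positive integer. The general case differs only by a sign and a shorter last step. By (\ref{J}), $n=O(\log\lambda)$.

Put $q_0=q$. Given $q_k$, start from a frame realizing $\acal(q_k)$. Move it to the base point of $q_k$ with $\alpha=0$, and then transport it for unit time along the geodesic of $q_k$ with $\alpha=1$. Lemma \ref{PROP} gives $q_{k+1}$ with
$$d(q_{k+1},G^1q_k)\le C\sigma,\qquad \acal(q_{k+1})\ge h^m\acal(q_k).$$
Since $h^{mn}\ge e^{-1/2\hbar}$, all these points lie in $\wcal$.

Put $d_k=d(q_k,G^kv)$ and $J_k=J_k(v)$. Linearize each step along the orbit of $v$. As long as the $d_j$ are small, (\ref{J}) gives
$$d_k\le C\delta J_k+C\sum_{j<k}\frac{J_k}{J_{j+1}}\,(\sigma+d_j^2).$$
Now $\sum_j J_j^{-1}\le C$ and $\sum_{j<k}J_j\le CJ_k\le CJ_n$. If $\delta J_n$ is small enough, induction on $k$ therefore gives $d_k\le C\delta J_k$ for all $k\le n$.
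\end{proof}

\section{Proof of Lemma \ref{HOLES} and Lemma \ref{DENSE}}

In this section $m=2$.

\subsection{Reduction to one variable}

Take a frame $\omega$ at a point where $|\phi|\ge c$. By Fourier inversion,
$$\int\langle\chi\phi_\omega,\gamma_{(0,\eta)}\rangle\,d\eta=(2\pi h)^2(\pi h)^{-1/2}\phi_\omega(0).$$
By (\ref{ELL}), the integrand has modulus at least $h^C$ for some $\eta$ with $||\eta|-1|\le h^{1/3}$. Rotate the frame so that $\eta=(\eta_1,0)$ with $\eta_1>0$, and let $v_0$ be the unit covector in this direction.

At $v_0$, the $(y_1,\eta_1)$-plane is spanned by the flow direction and the radial direction. The $(y_2,\eta_2)$-plane is spanned by the stable and unstable lines. Choose a linear symplectic map $L_0$ of the second plane, of bounded norm, which sends the first axis to the stable line and the second axis to the unstable line.

Expand the Gaussian in $y_2$ in phase space translates of $\hat L_0\gamma$. Translations by more than $h^{1/3}$ contribute $O(h^\infty)$. So there is an affine map $L$, with linear part $L_0$ and with $|L(0)|\le h^{1/3}$, such that
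$$|\langle\chi\phi_\omega,\gamma_{(0,\eta_1)}\otimes\hat L\gamma\rangle|\ge h^C .$$
Here the two factors are functions of one variable. Define $f\in L^2(\R)$ by
$$\langle f,\psi\rangle=\big\langle\chi\phi_\omega,\ \gamma_{(0,\eta_1)}\otimes\hat L\big(\sigma^{-1/2}\psi(\cdot/\sigma)\big)\big\rangle .$$
The dilation changes Planck's constant from $h$ to $\hbar$. We have
\begin{equation}\label{LOWER}
\|f\|\le1,\qquad |\langle f,\gamma^\hbar\rangle|\ge h^C .
\end{equation}

Let $v^s(x)$ and $v^u(x)$ be constant speed parametrizations of the stable and unstable curves through $v_0$. We take their velocities at $x=0$ to be $\sigma L_0(1,0)$ and $\sigma L_0(0,1)$. Put $b=\lfloor h^{-\theta}\rfloor$, where $\theta>0$ is a small constant depending only on $(M,g)$, and
$$\psi_x(y)=(b^2/\pi\hbar)^{1/4}e^{-b^2(y-x)^2/2\hbar}.$$

\begin{lem}\label{MODEL}
Let $|x|\le3b$ and $t\ge0$. If $|\langle f,\psi_x\rangle|\ge e^{-1/\hbar}$ and $b^{-1}\le\sigma J_{-t}(v^s(x))\le b^{1/2}$, then
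$$d(G^{-t}v^s(x),\wcal)\le b^{-1/3}.$$
The same holds with $f,v^s,-t$ replaced by $\hat f,v^u,t$.
\end{lem}

\begin{proof}
We have $|\langle f,\psi_x\rangle|=|\langle\chi\phi_\omega,\hat S_0\gamma\rangle|$, where
$$dS_0={\rm Id}\oplus L_0\,{\rm diag}(b^{-1},b).$$
The center $S_0(0)$ lies within $C(h^{1/3}+\sigma^2b^2)$ of $v^s(x)$.

Choose $t_1$ with $J_{-t_1}(v_0)=b$. Then $t_1\le C\log b$, so up to this time the first two derivatives of the flow are bounded by $b^C$, with $C$ independent of $\theta$. Transport the frame backwards along the geodesic of $v_0$ for time $t_1$, with $\alpha=-1$. If $\theta$ is small, the hypotheses of Lemma \ref{PROP} hold. Moreover $S_{t_1}(0)$ lies within $\sigma$ of $G^{-t_1}v^s(x)$, and the differentials of $G^{-t_1}$ at $S_0(0)$ and at $v_0$ differ by at most $1/b$.

At $v_0$ this differential expands the stable line by $b$ and contracts the unstable line by a factor comparable to $b$. On the $(y_1,\eta_1)$-plane it is a shear of size $t_1$. Hence $\|dS_{t_1}\|\le C\log b$.

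Lemma \ref{PROP} now gives a point $q$ with $\acal(q)\ge h^2e^{-1/\hbar}$, within $\delta=C\sigma\log b$ of $G^{-t_1}v^s(x)$. By bounded distortion, $J_{-t_1}(v^s(x))\asymp b$. The assumption $\sigma J_{-t}\ge1/b$ forces $t\ge t_1$. Applying Lemma \ref{FOLLOW} from time $-t_1$, we obtain
$$d(G^{-t}v^s(x),\wcal)\le C\,\frac{\log b}{b}\,\sigma J_{-t}(v^s(x))\le b^{-1/3}.$$
The Fourier transform exchanges the two axes, so the second statement follows in the same way with time reversed.
\end{proof}

\subsection{Proof of Lemma \ref{HOLES}}

Let $\Omega=\{v\in S^*M:d(v,\wcal)>4r\}$, and let $\Omega^{\delta}$ denote its $\delta$-neighborhood in $S^*M$. We may assume that $\Omega\ne\emptyset$ and that $\log^2(1/r)\le\log\lambda$. Then any fixed power of $r$ exceeds any fixed positive power of $h$.

{\it Step 1: arcs meet the holes.} There is a time $T_r=C\log(1/r)$ such that, for every unstable arc $\Gamma$ of length between $r$ and $2r$,
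\begin{equation}\label{HIT}
|\Gamma\cap G^{-T_r}\Omega^r|\ge c\,\mu(\Omega)\,|\Gamma| .
\end{equation}
To see this, let $U$ be the union of the weak stable discs of radius $cr$ centered on $\Gamma$. Here $c$ is so small that the forward images of these discs have diameter less than $r/2$. Choose functions $0\le f_1,f_2\le1$ with Lipschitz norms $O(1/r)$ as follows. The function $f_1$ is supported in $U$ and has integral at least $cr^3$. The function $f_2$ is supported in $\Omega^{r/2}$ and equals $1$ on $\Omega^{r/4}$, so that $\int f_2\ge\max(\mu(\Omega),cr^3)$.

For a suitable $T_r$, (\ref{MIX}) gives $\mu(U\cap G^{-T_r}\Omega^{r/2})\ge cr^3\mu(\Omega)$. This set lies in the union of the discs centered on $\Gamma\cap G^{-T_r}\Omega^r$. By absolute continuity that union has measure at most $Cr^2|\Gamma\cap G^{-T_r}\Omega^r|$, which proves (\ref{HIT}). The same holds for stable arcs with time reversed.

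{\it Step 2: the surviving set.} Flow the arc $v^s([-1,1])$ backwards until it has length $r$. Flow it backwards for a further time $T_r$, cut the image into arcs of length between $r$ and $2r$, and discard those which meet $\Omega^r$. Repeat this on each remaining arc, for a total of
$$n=\Big\lfloor\frac{\log b}{2\Lambda T_r}\Big\rfloor\ge\frac{c\log\lambda}{\log(1/r)}$$
generations. Each arc corresponds to an interval of the parameter $x$.

At generation $j$ we have $cr\le\sigma J_{-t}\le Cre^{\Lambda jT_r}\le b^{1/2}$, if $r_0$ is small. So the parameter intervals of that generation have length at least $ce^{-\Lambda jT_r}\ge1/b$. Discarded arcs are at distance more than $r>b^{-1/3}$ from $\wcal$. By Lemma \ref{MODEL},
$$|\langle f,\psi_x\rangle|<e^{-1/\hbar}\qquad\mbox{for every discarded parameter }x .$$
By (\ref{HIT}) and bounded distortion, each generation removes at least a proportion $c\mu(\Omega)$ of each surviving parameter interval. The final survivors therefore have measure at most $2e^{-cn\mu(\Omega)}$.

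{\it Step 3: the gaps.} For each integer $j$ with $-2b\le j<2b$, apply one generation of the same procedure, in forward time, to the arc $v^u([j,j+1])$. At least one arc is discarded. By Lemma \ref{MODEL}, $[j,j+1]$ contains an interval of length $3a$ on which $|\langle\hat f,\psi_x\rangle|<e^{-1/\hbar}$. Here $a=r^{C_1}$ for a constant $C_1$.

{\it Step 4: the uncertainty principle.} Define $\beta>0$ by $\coth\beta=b^2$, and put
$$F=\exp\big(-\beta(x^2+\hbar^2D_x^2)/2\hbar\big)f .$$
Then $\|F\|\le1$, and $|\langle F,\gamma^\hbar\rangle|\ge h^C$ by (\ref{LOWER}). Mehler's formula gives
$$|F(x)|\le\hbar^{-1}e^{-x^2/2b^2\hbar}\,|\langle f,\psi_{x/\cosh\beta}\rangle| .$$
The oscillator commutes with the Fourier transform, so the same inequality relates $\hat F$ to $\hat f$. Note that $\cosh\beta=1+O(b^{-4})$.

Divide $[-1,1]$ into intervals of length $\ell=1/b$. Let $X$ be the union of those which contain a point $x$ such that $x/\cosh\beta$ survives in Step 2. The surviving intervals have length at least $\ell$, so $|X|\le Ce^{-cn\mu(\Omega)}$. Let $Y$ be $[-2b,2b]$ with the middle thirds of the intervals of Step 3 removed.

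All hypotheses of Proposition \ref{UP} now hold, except possibly $|X|\le a^2$. Its conclusion fails, because $e^{-a/100\hbar}=O(h^\infty)$. Hence
\begin{equation}\label{KEY}
Ce^{-cn\mu(\Omega)}\ge|X|>r^{2C_1}.
\end{equation}
Thus $\mu(\Omega)\le C\log(1/r)/n$, which is the assertion. \qed

\subsection{Proof of Lemma \ref{DENSE}}

Take $r=s^5$ in the definition of $\Omega$. Lemma \ref{HOLES} gives $\mu(\Omega)\le Ct_*\eps$. If $v\notin\gcal$, then $G^tv\in\Omega$ for all $|t|\le t_*$.

Let $\rho\le s^{1/3}$, and let $A\subset S^*M$ be a nonempty set with $d(A,\gcal)\ge C_2\rho$. Let $V$ be the $\rho$-neighborhood of $G^{[0,1]}A$. If the constant $C_2$ is large, then $G^nV\subset\Omega$ for all integers $0\le n\le t_*-1$.

Suppose that every unstable arc of length at most $1$ meets $V$ in a set of length at most $\nu\rho$. We claim that
\begin{equation}\label{SPREAD}
\mu(V)\le C\eps\log(2+\nu).
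\end{equation}
Let $\Gamma_v$ be the unstable arc of radius $\rho$ about $v$. If $c_*$ is small, then $G^n\Gamma_v$ has length at most $1$ for $n\le t_*$. Hence $|\Gamma_v\cap G^{-n}V|\le Ce^{-cn}\nu\rho$. Average this over $v$ in the $\rho$-neighborhood of $V$, which has measure at most $C\mu(V)$. We obtain
$$\mu(V\cap G^{-n}V)\le\min(1,C\nu e^{-cn})\,\mu(V).$$
The sum over $n$ is at most $C\mu(V)\log(2+\nu)$. The Cauchy--Schwarz inequality, applied to $\sum_{0\le n\le t_*-1}1_{G^nV}$, now gives $\mu(\Omega)\ge ct_*\mu(V)/\log(2+\nu)$. This proves (\ref{SPREAD}).

First let $A=S^*_xM$. Then $\mu(V)\asymp\rho$. By transversality we may take $\nu=C$. So (\ref{SPREAD}) forces $\rho\le C\eps$, which proves the last assertion of the lemma.

Next let $A=\{v:d(v,\gcal)\ge C_2\rho\}$, and assume that it is nonempty. Then $\mu(V)\ge c\rho^2$. Suppose that an unstable arc of length at most $1$ meets $V$ in a set of length $l$. Thicken this set by $\rho$ along stable curves, and flow it for unit time. The result has measure at least $cl\rho$. It lies in the $C\rho$-neighborhood of $G^{[0,2]}A$, whose measure is at most $C\mu(V)$. So we may take $\nu=C\mu(V)/\rho^2\ge c$, and (\ref{SPREAD}) becomes
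$$\frac{\nu}{\log(2+\nu)}\le\frac{C\eps}{\rho^2}.$$
It follows that $\rho\le C\eps^{1/2}$, and that $\mu(A)\le C\eps\log(2+\eps/\rho^2)$. The first inequality is the bound on $\sup d(\cdot,\gcal)$. The second gives
$$\int d(v,\gcal)^2\,d\mu\le C\eps\int_0^{C\eps^{1/2}}\rho\log(2+\eps/\rho^2)\,d\rho\le C\eps^2 .$$
\qed

\section{Proof of Lemma \ref{POT} and of the theorems}

\subsection{Proof of Lemma \ref{POT}}

Here $m$ is arbitrary. For a large constant $C_3$, put
$$\zcal=\{\zeta\in M_{\tau_0}:\ I(\zeta)\le C_3s^2\}.$$

\begin{lem}\label{LEAF}
If $v\in\gcal$ and $0\le\tau\le\tau_0$, then $d(\zeta(v,\tau),\zcal)\le Cs$.
\end{lem}

\begin{proof}
Let $r=s^5$. Write $v=G^tv_1$, where $|t|\le t_*$ and $d(v_1,q)\le4r$ for some $q\in\wcal$. Take a frame realizing $\acal(q)$, and let $z=(y_0,\eta)$ be the coordinates of $q$. Put $e=g(y_0)^{-1}\eta$.

In the integral $\langle\chi\phi_\omega,\gamma_z\rangle$, deform the contour to $\tilde y=y-ir\vartheta(y)e$. Here $0\le\vartheta\le1$ is a fixed cutoff, supported in $|y-y_0|<\epsilon_0$ and equal to $1$ near $y_0$. We have $\eta\cdot e=1+O(r)$. At the point $\tilde y$ we have $|\xi|_g=r\vartheta+O(r^2+r|y-y_0|)$. So the integrand is bounded by
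$$h^{-C}\exp\frac1h\Big(-I(\tilde y)+Cr^2+Cr|y-y_0|-\tfrac12|y-y_0|^2\Big).$$
The integral has modulus at least $\exp(-2\sigma^2/h)$, and $\sigma\ll r$. Since $I\ge0$, there is $y$ with $|y-y_0|\le Cr$ and $I(\tilde y)\le Cr^2$. This point has the form $\zeta(v_2,\tau_1)$, with $\tau_1\asymp r$ and $d(v_1,v_2)\le Cr$.

Consider the nonnegative superharmonic function $w(t',\tau')=I(\zeta(G^{t'}v_2,\tau'))$. Let $D_{t'}$ be the disc of radius $\tau_0/2$ centered at $(t',\tau_0/2)$. Comparison with the radial harmonic function on $D_0\setminus\frac12D_0$ gives
$$\inf_{\frac12D_0}w\le Cw(0,\tau_1)/\tau_1\le Cr .$$
The mean value inequality along a chain of discs then gives $\int_{\frac12D_t}w\le Ce^{C|t|}r$. Means of $w$ over concentric discs decrease with the radius. So for $c_*$ small,
$$\int_{D_t}w\le Cs^4 .$$
The point $(t,\tau)$ lies in $\overline{D_t}$. Hence there is a point of $D_t$ within distance $s$ of it at which $w\le Cs^2$. Finally, $d(v,G^tv_2)\le Ce^{C|t|}r\le s$.
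\end{proof}

On a compact subset of $M_{\tau_0}\setminus M$, the function $I$ is a smooth function, with derivatives independent of $\lambda$, minus a plurisubharmonic function. In holomorphic coordinates, its mean over a small ball of radius $\rho$ centered at a point of $\zcal$ is therefore at most $C(s^2+\rho^2)$. Since $I\ge0$, it follows that for $\zeta$ in such a compact set and small $\rho$,
\begin{equation}\label{MV}
\int_{B(\zeta,3\rho)}I\le C\rho^{2m+2}\qquad\mbox{if }\ \rho\ge\varrho(\zeta):=s+d(\zeta,\zcal).
\end{equation}
By Lemma \ref{LEAF},
\begin{equation}\label{RHO}
\varrho(\zeta(v,\tau))\le C\big(s+d(v,\gcal)\big).
\end{equation}

Let $K=\{\tau_0/3\le|\xi|_g\le2\tau_0/3\}$ and $R=s^2+\int d(v,\gcal)^2\,d\mu$. We claim that $\int_KI\le CR$.

If $R$ is small, then so is $\sup d(\cdot,\gcal)$. Choose disjoint balls $B(\zeta_i,\varrho(\zeta_i)/2)$, with $\zeta_i\in K$, whose fivefold dilates cover $K$. On each of these balls $\varrho\asymp\varrho(\zeta_i)$. Summing (\ref{MV}) bounds $\int_KI$ by $C\int\varrho^2$ over a neighborhood of $K$, and (\ref{RHO}) gives the claim. If instead $R\ge c$, it suffices to show that $\int_KI\le C$. This follows from the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, since $\zcal$ meets $K$.

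Finally put $\bar I(\tau)=\int I(\zeta(v,\tau))\,d\mu(v)$. Because $\mu$ is invariant, $\bar I$ is an average of superharmonic functions of $(t,\tau)$ which does not depend on $t$. So it is concave and nonnegative on $(0,\tau_0)$. It is at most $CR$ at some point of $[\tau_0/3,2\tau_0/3]$, and hence at most $3CR$ on the whole interval. Fatou's lemma covers the endpoints. Since $\ecal(\phi)\le\sup\bar I+C_0h\log\lambda$, Lemma \ref{POT} follows. \qed

\subsection{Proof of Theorems \ref{RATE} and \ref{SMALL}}

Lemmas \ref{DENSE} and \ref{POT} give $\ecal(\phi)\le C\eps^2$. Thus $\|I\|_{L^1(M_{\tau_0})}\le C\eps^2$, and Theorem \ref{RATE} follows from (\ref{PL}).

By Lemma \ref{DENSE} and (\ref{RHO}), $\varrho\le C\eps^{1/2}$ everywhere. Cover a ball $B\subset K$ of radius $\rho\ge\eps^{1/2}$ by balls of radius $C\eps^{1/2}$, and apply (\ref{MV}). This gives $\int_BI\le C_K\eps\rho^4$, and Theorem \ref{SMALL} follows from (\ref{PL}). \qed

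\subsection{Proof of Corollary \ref{REAL}}

Use normal coordinates at $x$. Let $N_{\C}(\rho)$ and $N_{\R}(\rho)$ be the suprema of $\log|\phi^{\C}|$ on the complex and real balls of radius $\rho$. By the last assertion of Lemma \ref{DENSE} and by Lemma \ref{LEAF} with $\tau=0$, the set $\zcal$ meets the complex ball of some radius $\rho_1=C\eps$. Thus
$$N_{\C}(\rho_1)\ge-C\lambda\eps,\qquad N_{\C}(8\rho_1)\le C\lambda\eps,$$
the second inequality because $I\ge0$. Since $N_{\C}$ is convex in $\log\rho$, we have $N_{\C}(8\rho)-N_{\C}(\rho)\le C\lambda\eps$ for all $\rho\le\rho_1$.

The two constants theorem gives $N_{\C}(\rho)\le\kappa N_{\R}(\rho)+(1-\kappa)N_{\C}(8\rho)$, with an absolute constant $\kappa>0$. Therefore
\begin{equation}\label{GROWTH}
N_{\C}(8\rho)-N_{\R}(\rho)\le C\lambda\eps\qquad(\rho\le\rho_1).
\end{equation}
This proves the doubling inequality for $\rho\le\rho_1$, and with it the bound on orders of vanishing. For larger $\rho$, use $N_{\R}(\rho_1)\ge-C\lambda\eps$ and $\sup_M|\phi|\le\lambda^C$.

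If $\phi$ is real, Jensen's formula and integral geometry bound its nodal length in $B(x,\rho)$ by $C\rho\,(1+N_{\C}(8\rho)-N_{\R}(\rho))$; see \cite[\S6]{DF}. By (\ref{GROWTH}) this is $O(\lambda\eps^2)$ when $\rho=\eps$. Larger balls are handled by covering. \qed

\subsection{Proof of Theorem \ref{MEAN}}

Put $T=c\log\lambda$, with $c$ small, and
$$R_T(v)=\int_{S^*M}d\big(v',G^{[0,T]}v\big)^2\,d\mu(v').$$
Extend $R_T$ to be homogeneous of degree $0$. Fix finitely many frames whose balls $|y|\le\epsilon_0/2$ cover $M$, and use the same coherent states $\gamma_z$, with $h=1/\lambda$, for all $\lambda_j\in[\lambda/2,\lambda]$.

For each $j$, the measures $(2\pi h)^{-m}|\langle\chi\phi_{j,\omega},\gamma_z\rangle|^2dz$ give total mass at least $c$ to the set of $(\omega,z)$ where
$$|y|\le\epsilon_0,\qquad\big||\eta|_g-h\lambda_j\big|\le h^{1/3},\qquad|\langle\chi\phi_{j,\omega},\gamma_z\rangle|\ge h^{m}.$$
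With respect to the Planck constant $1/\lambda_j$, such a state $\gamma_z$ has the form $\hat S_0\gamma$ with $dS_0$ bounded. Lemmas \ref{PROP} and \ref{FOLLOW} then show that the orbit segment of length $T$ starting at $(y,\eta/|\eta|_g)$ lies in the set $\gcal$ of $\phi_j$. By Lemma \ref{POT}, $\ecal(\phi_j)\le C(s^2+R_T(z))$. Integrate in $z$, and sum over $j$ using Bessel's inequality:
$$\sum_{\lambda/2\le\lambda_j\le\lambda}\ecal(\phi_j)\le C\lambda^m\Big(s^2+\int R_T\,d\mu\Big).$$

Fix $v'$, and let $\rho\ge\rho_0:=\eps^{1/(2m-2)}$. Choose $0\le f\le1$ supported in $G^{[-1,1]}B(v',\rho)$, with $\int f\asymp\rho^{2m-2}$ and $\|f\|_{\rm Lip}\le C/\rho$. By (\ref{MIX}), its correlation function is at most $C\min(\rho^{2m-2},\rho^{-2}e^{-c|t|})$. Chebyshev's inequality for $\int_1^{T-1}f\circ G^t\,dt$ gives
$$\mu\{v:d(v',G^{[0,T]}v)>\rho\}\le\frac{C\log T}{T\rho^{2m-2}}\le C(\rho_0/\rho)^{2m-2}.$$
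Since $m\ge3$, integration against $\rho\,d\rho$ yields $\int R_T\,d\mu\le C\rho_0^2$. \qed

\subsection{Final remarks}\label{FINAL}

\medskip

\noindent{\bf (i)} We explain the relation with multiplicities. On a surface, the $(k-1)$-jets of solutions of $\Delta_g\phi=\lambda^2\phi$ at a point form a space of dimension at most $2k-1$. This also holds at complex points near $M$. So an eigenvalue of multiplicity at least $2k$ has an eigenfunction vanishing to order at least $k$ at any such point. A bound $o(\lambda/\log\lambda)$ on orders of vanishing would therefore give the same bound on multiplicities.

Now take the point off $M$, and put $\delta=k/\lambda$. Subtract from $|\xi|_g$ its linear part at that point and apply the Schwarz lemma. This gives $I\ge c\delta$ on a ball of radius $c\delta^{1/2}$. By superharmonicity along the complex geodesics, $I\ge c\delta/\log(1/\delta)$ on a set of volume $c\delta$. Hence a bound $\ecal(\phi)=O((\log\lambda)^{-2-c})$ for all eigenfunctions would give multiplicities $O(\lambda(\log\lambda)^{-1-c'})$.

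\medskip

\noindent{\bf (ii)} The factor $\log\log\lambda$ in $\eps$ comes from (\ref{KEY}). Proposition \ref{UP} requires the surviving set to be smaller than a power of the size of the holes, rather than smaller than a fixed constant. The other logarithm in Lemma \ref{HOLES} is the mixing time, and it is recovered in (\ref{SPREAD}).

\medskip

\noindent{\bf (iii)} Dimension two is used most seriously in hypothesis (1) of Proposition \ref{UP}. Small holes cut an unstable curve into bounded pieces, but they do not disconnect an unstable manifold of higher dimension.

\end{document}
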